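# The Erdős similarity conjecture holds for every sum of two infinite sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain proved in 1987 that a sum of three infinite sets of reals is never measure universal. For two summands this was known only under restrictions on the rate of decay. We prove it for any two infinite sets. A single compact set of almost full measure avoids $f(A)+g(B)$ for all bi-Lipschitz maps $f,g$, in every dimension. The proof is elementary. It uses a Kronecker-type construction resembling one of Buczolich, Hanson, Maga and Vértesy, but with a frequency that depends on the position.

## 1. Introduction

A set $X\subset\mathbb R$ is *measure universal* if every measurable set of positive Lebesgue measure contains a copy $x+tX$ with $t\ne0$. Finite sets are universal. Erdős [6] conjectured in 1974 that no infinite set is; see the survey [12].

### Previous results

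Falconer [7] and Eigen [5] proved the conjecture for sequences $a_n\downarrow0$ with $a_{n+1}/a_n\to1$. Recent preprints of OpenAI [16] prove it for geometric sequences; see also the exposition [9]. Jiang and Xi [10] extend this to null sequences whose adjacent ratios are bounded below.

Additive structure can replace assumptions on decay. Bourgain [2] proved that $A+B+C$ is not universal whenever $A,B,C$ are infinite. The corresponding statement for $A+B$ is described in [15] as "one of the main open cases". The best results on it were the following.

* Kolountzakis's criterion [13] applies to $\{2^{-n^\alpha}\}+\{2^{-n^\alpha}\}$ for $0<\alpha<2$ (see [12]).
* Mora Cuéllar, Iosevich, Kulkarni, Rojas Aravena and Yavicoli [15] proved that $A+B$ is not universal if $A$ and $B$ contain lacunary sequences with
$$\limsup_{u\to\infty} I(u)J(u)/u=\infty,$$
where $I(u)$ and $J(u)$ count the terms that are at least $e^{-u}$. They also give a variant using packing numbers.
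* Burgin and Yip [4] extended this conclusion to polynomial images, under the same counting condition.

None of these results applies, for example, to $\{2^{-2^m}+2^{-2^n}:m,n\ge1\}$.

### New results

We settle the two-summand case.

**Theorem 1.** *Let $A,B\subset\mathbb R$ be infinite and let $\varepsilon>0$. There is a compact set $E\subset[0,1]$ of measure greater than $1-\varepsilon$ such that*
$$x+sA+tB\not\subset E\qquad\text{for all }x\in\mathbb R\text{ and all }s,t\ne0.$$
*In particular, $A+B$ is not measure universal.*

This follows from a finite statement that is uniform in the two sets. Throughout, $|\cdot|$ is the maximum norm on $\mathbb R^d$. A map $f$ is *$K$-bi-Lipschitz* if $K^{-1}|p-q|\le|f(p)-f(q)|\le K|p-q|$ on its domain. *Periodic* means invariant under translation by $\mathbb Z^d$. For a periodic measurable set $G$, we write $\mu(G)$ for the Lebesgue measure of $G\cap[0,1)^d$.

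**Theorem 2.** *For every $d\ge1$, $K\ge1$ and $\varepsilon>0$ there is $N$ with the following property. Suppose that $A,B\subset\mathbb R^d$ each have at least $N$ points and diameter at most $1$. Then there is an open periodic set $G$ with $\mu(G)<\varepsilon$ that meets $f(A)+g(B)$ for all $K$-bi-Lipschitz maps $f:A\to\mathbb R^d$ and $g:B\to\mathbb R^d$.*

**Theorem 3.** *Let $d\ge1$ and $\varepsilon>0$.*

*(a) If $A,B\subset\mathbb R^d$ are infinite, there is a compact $E\subset[0,1]^d$ of measure greater than $1-\varepsilon$ that contains no set $f(A)+g(B)$ with $f,g$ bi-Lipschitz.*

*(b) Suppose that for every $n$ the set $X\subset\mathbb R^d$ contains a sum of two $n$-element sets. Then there is a compact $E\subset[0,1]^d$ of measure greater than $1-\varepsilon$ that contains no set $x+TX$ with $x\in\mathbb R^d$ and $T\in GL_d(\mathbb R)$.*

*(c) If $A,B\subset\mathbb R^d$ are nonempty perfect sets, there is a null $G_\delta$ set $Y$ that meets every set $f(A)+g(B)$ with $f,g$ bi-Lipschitz.*

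Theorem 1 is part (a) with $d=1$, $f(a)=x+sa$ and $g(b)=tb$. Part (a) can fail when one summand is finite (Section 5).

For $d=1$, part (c) gives $A+B+\lambda Y=\mathbb R$ for every $\lambda\ne0$: to represent $r$, take $f(a)=(r-a)/\lambda$ and $g(b)=-b/\lambda$. Jung and Lai [11] conjectured that every perfect set admits such a null set $Y$. Results in this direction under quantitative size assumptions appear in [14, 17]. Part (c) proves their conjecture for all sums of two perfect sets, however thin.

We do not prove the full Erdős conjecture. Our argument says nothing about a single sequence such as $\{2^{-2^n}\}$.

### The method and its sources

Our construction resembles one in the proof of Theorem 3.1 in the paper of Buczolich, Hanson, Maga and Vértesy [3] on series $\sum_\lambda f(x+\lambda)$. They use Kronecker's theorem to find a frequency $\omega$ that spreads one block of translations evenly around the circle and sends other translations close to $0$. A thin periodic set of frequency $\omega$ then meets every translate of the block, while the other translations barely move it. Related uses of lacunarity are classical in the theory of sweeping out [1].

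In the similarity problem the block is distorted by an unknown map, so we do not know which frequency to use. However, a list of $M$ frequencies is enough for all distortions of bounded size, with $M$ independent of the scales. A sumset contains many translates of the *same* distorted block. We let the frequency depend on the position, so that $M$ of these translates try all $M$ frequencies.

One such trial works only for a small proportion of base points, so we repeat it at many scales. The rule that assigns frequencies to positions, and its repetition, are a deterministic adaptation of the routing idea of [16]. Exceptional base points are deleted, as in [13].

Taking the union of the thin sets from all the trials would cost too much measure. The new step is to **add their frequencies**, and to use the scales of the two summands in **opposite orders**. Earlier trials then contribute the same frequency at all $M$ translates, and Kronecker approximation absorbs it. Later trials contribute frequencies too low to affect the block.

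The proofs of Theorems 1–3 use none of the cited results.

## 2. Two lemmas

Write $\|y\|$ for the distance from $y\in\mathbb R^d$ to $\mathbb Z^d$, and also for the distance from a real number to $\mathbb Z$. Write $|\omega|_1$ for the $\ell^1$ norm, so that $|\omega\cdot v|\le|\omega|_1|v|$.

In Sections 2 and 3 we fix $d\ge1$ and $L\ge1$, and all constants may depend on them. A vector $v\in\mathbb R^d$ *has size* $r$ if
$$r\le|v|\le Lr.$$
For $\Lambda\ge1$, a list $r_1,\dots,r_n$ of positive numbers is *$\Lambda$-lacunary* if
$$r_1\le1/\Lambda\quad\text{and}\quad r_{i+1}\le r_i/\Lambda\quad(1\le i<n).$$
Every sublist of such a list is $\Lambda'$-lacunary for $1\le\Lambda'\le\Lambda$.

### Kronecker approximation with boundedly many frequencies

**Lemma 4.** *For every integer $\ell\ge2$ there are $M,\Lambda_0\ge1$ with the following property. For every $\Lambda_0$-lacunary list $b_1,\dots,b_\ell$ there are $\omega_1,\dots,\omega_M\in\mathbb Z^d$ such that:*

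*(i) $|\omega_i|_1\le\Lambda_0/b_\ell$ for every $i$;*

*(ii) for all vectors $\beta_j$ of size $b_j$ and all real numbers $\theta_j$, there is an index $i$ with*
$$\|\omega_i\cdot\beta_j-\theta_j\|\le1/\ell\qquad(j=1,\dots,\ell).$$

*Proof.* Put
$$k=\lceil4L\ell\rceil,\qquad \Lambda_0=k\ell,\qquad M=(dk)^\ell,\qquad q_j=\Big\lfloor\frac1{2L\ell b_j}\Big\rfloor.$$
Since $b_j\le1/k$, we have
$$\frac1{4L\ell b_j}\le q_j\le\frac1{2L\ell b_j}.$$
Let $e_1,\dots,e_d$ be the standard basis. Let $\omega_1,\dots,\omega_M$ list, with repetitions allowed, the vectors
$$\sum_{r=1}^\ell q_rv_r,\qquad v_r\in\{me_s:1\le m\le k,\ 1\le s\le d\}.$$
Each has $\ell^1$ norm at most $\ell kq_\ell\le\Lambda_0/b_\ell$. This proves (i).

Now let the $\beta_j$ and $\theta_j$ be given. For each $j$ there is a coordinate $s$ with $|e_s\cdot\beta_j|=|\beta_j|$. The number $\tau=q_je_s\cdot\beta_j$ satisfies
$$\frac1k\le|\tau|\le\frac1{2\ell}.$$
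Hence every real number lies within $1/(2\ell)$, modulo $1$, of one of $\tau,2\tau,\dots,k\tau$. We can therefore choose $v_\ell,v_{\ell-1},\dots,v_1$, in this order, so that
$$\Big\|\sum_{r\ge j}q_rv_r\cdot\beta_j-\theta_j\Big\|\le\frac1{2\ell}\qquad(j=1,\dots,\ell).$$
For $r<j$, lacunarity gives
$$|q_rv_r\cdot\beta_j|\le\frac{kLb_j}{2L\ell b_r}\le\frac{k}{2\ell\Lambda_0}=\frac1{2\ell^2}.$$
These terms together contribute at most $1/(2\ell)$, which proves (ii). ∎

### Colourings that identify a translation

**Lemma 5.** *For every integer $M\ge1$ and every $\eta>0$ there are $H,\Lambda_1\ge1$ with the following property. Let*
$$a_{1,1},\dots,a_{1,M},\ a_{2,1},\dots,a_{2,M},\ \dots,\ a_{H,1},\dots,a_{H,M}$$
*be $\Lambda_1$-lacunary. Then there are periodic Borel maps $c_1,\dots,c_H:\mathbb R^d\to\{1,\dots,M\}$ and a periodic Borel set $W$ with $\mu(W)\le\eta$ such that every $x\notin W$ satisfies:*

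*(i) for every $h$, we have $c_h(x+v)=c_h(x)$ whenever $|v|\le La_{h,M}/\Lambda_1$;*

*(ii) for some $h$, we have $c_h(x+\alpha)=i$ for every $i\le M$ and every $\alpha$ of size $a_{h,i}$.*

*Proof.* Choose a positive integer $w$ such that $\kappa=2^{-w}\le1/(32L)$. Choose a positive integer $H$ with
$$(1-\kappa^{dM})^H\le\eta/2,$$
and then put $\Lambda_1=\max\{2/\kappa,\ 8dHM/\eta\}$.

Let $Q_{h,i}$ be the power of two satisfying
$$\frac1{8L}<Q_{h,i}\,a_{h,i}\le\frac1{4L}.\tag{1}$$
It is an integer, since $a_{h,i}\le1/\Lambda_1\le1/(8L)$. Define $c_h(y)$ to be the least $i$ with $\|Q_{h,i}y\|>2\kappa$, and put $c_h(y)=M$ if there is no such $i$. Set
$$
\begin{aligned}
R_h&=\{x:\ Q_{h,i}x\in[0,\kappa)^d+\mathbb Z^d\text{ for all }i\le M\},\\
V&=\{x:\ \big|\,\|Q_{h,i}x\|-2\kappa\,\big|\le1/\Lambda_1\text{ for some }h,i\},\\
W&=V\cup\big(\mathbb R^d\setminus(R_1\cup\dots\cup R_H)\big).
\end{aligned}
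$$

*The measure of $W$.* The condition $2^mx\in[0,\kappa)^d+\mathbb Z^d$ says that the binary digits in places $m+1,\dots,m+w$ vanish in every coordinate of $x$. By (1), consecutive numbers $Q_{h,i}$ have ratio at least $\Lambda_1/2\ge2^w$. So different pairs $(h,i)$ involve disjoint blocks of digits. The sets $R_h$ are therefore independent under $\mu$, each of measure $\kappa^{dM}$. The complement of their union has measure at most $\eta/2$.

Multiplication by a positive integer preserves Lebesgue measure on the torus. The function $\rho\mapsto\mu\{y:\|y\|\le\rho\}=\min(1,2\rho)^d$ is $2d$-Lipschitz on $[0,\infty)$. Hence $\mu(V)\le4dHM/\Lambda_1\le\eta/2$, and so $\mu(W)\le\eta$.

*Property (i).* If $|v|\le La_{h,M}/\Lambda_1$, then (1) gives $|Q_{h,i}v|\le1/(4\Lambda_1)$ for every $i$. Since $x\notin V$, adding $v$ changes none of the comparisons that define $c_h(x)$.

*Property (ii).* Choose $h$ with $x\in R_h$, and let $\alpha$ have size $a_{h,i}$. By (1), $4\kappa<|Q_{h,i}\alpha|\le1/4$. Thus $\|Q_{h,i}\alpha\|>4\kappa$, and
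$$\|Q_{h,i}(x+\alpha)\|>4\kappa-\kappa>2\kappa.$$
For $i'<i$ we have $|Q_{h,i'}\alpha|\le1/(4\Lambda_1)\le\kappa$, so $\|Q_{h,i'}(x+\alpha)\|\le2\kappa$. Hence $c_h(x+\alpha)=i$. ∎

## 3. The construction

**Proposition 6.** *For every $\varepsilon\in(0,1)$ there are $n,\Lambda\ge1$ with the following property. For every $\Lambda$-lacunary list*
$$a_1,\dots,a_n,\ b_1,\dots,b_n$$
*there is an open periodic set $G$ with $\mu(G)<\varepsilon$ that meets*
$$\{x+\alpha_i+\beta_j:\ 0\le i,j\le n\}$$
*whenever $x\in\mathbb R^d$, $\alpha_0=\beta_0=0$, and $\alpha_i,\beta_j$ have sizes $a_i,b_j$ for $1\le i,j\le n$.*

*Proof.* **Step 1: parameters.** Choose an integer $\ell>12/\varepsilon$. Take $M,\Lambda_0$ from Lemma 4. Then take $H,\Lambda_1$ from Lemma 5 with $\eta=\varepsilon/2$. Finally put
$$\Lambda=\max\{\Lambda_1,\ \ell HL\Lambda_0\},\qquad n=H\max\{M,\ell\}.$$

We use only the first $HM$ of the $a$'s and the first $H\ell$ of the $b$'s. Relabel them in blocks
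$$\mathbf a_h=(a_{h,1},\dots,a_{h,M}),\qquad \mathbf b_h=(b_{h,1},\dots,b_{h,\ell}),$$
so that in decreasing order the list reads
$$\mathbf a_1,\ \mathbf a_2,\ \dots,\ \mathbf a_H,\ \mathbf b_H,\ \dots,\ \mathbf b_2,\ \mathbf b_1.\tag{2}$$
Relabel the vectors $\alpha_i,\beta_j$ in the same way.

Apply Lemma 5 to the numbers $a_{h,i}$, obtaining $c_1,\dots,c_H$ and $W$. Apply Lemma 4 to each block $\mathbf b_h$, obtaining $\omega_{h,1},\dots,\omega_{h,M}$.

If $h'>h$, then $b_{h,j}\le b_{h',\ell}/\Lambda$ by (2). So for every $\beta$ of size $b_{h,j}$, Lemma 4(i) gives
$$|\omega_{h',i}\cdot\beta|\le\frac{\Lambda_0Lb_{h,j}}{b_{h',\ell}}\le\frac1{\ell H}\qquad(h'>h,\ 1\le i\le M).\tag{3}$$

**Step 2: the set $G$.** Define
$$\xi(y)=\sum_{h=1}^H\omega_{h,c_h(y)}\in\mathbb Z^d,\qquad G_\theta=\{y:\ \|\xi(y)\cdot y-\theta\|\le3/\ell\}.$$
Each $G_\theta$ is a periodic Borel set, because $\xi$ is periodic, Borel and takes values in $\mathbb Z^d$. By Fubini's theorem,
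$$\int_0^1\mu(G_\theta)\,d\theta=\frac6\ell<\frac\varepsilon2.$$
Fix $\theta$ with $\mu(G_\theta)<\varepsilon/2$. By outer regularity on the torus, there is an open periodic set $G\supset W\cup G_\theta$ with $\mu(G)<\varepsilon$. This set depends only on the list of scales.

Now let $x$ and the vectors $\alpha_{h,i},\beta_{h,j}$ be given. If $x$ or one of the points $x+\alpha_{h,i}$ lies in $W$, we are done. Assume that none of them does.

**Step 3: one level tries every frequency.** Fix the index $h$ given by Lemma 5(ii) for $x$, and put
$$z_i=x+\alpha_{h,i}\qquad(1\le i\le M).$$
Then $c_h(z_i)=i$. For $h'<h$ we have $|\alpha_{h,i}|\le La_{h',M}/\Lambda$, so Lemma 5(i) gives $c_{h'}(z_i)=c_{h'}(x)$. Therefore
$$\xi(z_i)=\zeta+\omega_{h,i}+\rho_i,\qquad\text{where}\quad
\zeta=\sum_{h'<h}\omega_{h',c_{h'}(x)},\quad
\rho_i=\sum_{h'>h}\omega_{h',c_{h'}(z_i)}.$$
The vector $\zeta$ does not depend on $i$. By (3), $|\rho_i\cdot\beta_{h,j}|\le1/\ell$ for all $i$ and $j$.

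Apply Lemma 4(ii) to $\beta_{h,1},\dots,\beta_{h,\ell}$ with the targets
$$\theta_j=\frac j\ell-\zeta\cdot\beta_{h,j}.$$
It yields an index $i$ with $\|(\zeta+\omega_{h,i})\cdot\beta_{h,j}-j/\ell\|\le1/\ell$ for all $j$. For this $i$ write $z=z_i$. Then
$$\Big\|\xi(z)\cdot\beta_{h,j}-\frac j\ell\Big\|\le\frac2\ell\qquad(j=1,\dots,\ell).\tag{4}$$

**Step 4: the block at $z$ meets $G_\theta$.** Choose $j\in\{1,\dots,\ell\}$ with
$$\Big\|\xi(z)\cdot z-\theta+\frac j\ell\Big\|\le\frac1\ell,\tag{5}$$
and put $y=z+\beta_{h,j}$. By (2), $|\beta_{h,j}|\le La_{h',M}/\Lambda$ for every $h'\le H$. Since $z\notin W$, Lemma 5(i) shows that $c_{h'}(y)=c_{h'}(z)$ for every $h'$. Hence $\xi(y)=\xi(z)$. Adding (4) and (5), we obtain
$$\|\xi(y)\cdot y-\theta\|=\|\xi(z)\cdot z+\xi(z)\cdot\beta_{h,j}-\theta\|\le\frac3\ell.$$
Thus $y=x+\alpha_{h,i}+\beta_{h,j}$ lies in $G_\theta\subset G$. ∎

## 4. Proofs of the theorems

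Every large set contains a lacunary configuration.

**Lemma 7.** *Given $d,m$ and $\Lambda\ge1$, put $N=2\lceil2\Lambda\rceil^{dm}$. Every set $S\subset\mathbb R^d$ with at least $N$ points and diameter at most $1$ contains points $p_0,\dots,p_m$ such that the list $|p_1-p_0|,\dots,|p_m-p_0|$ is $\Lambda$-lacunary.*

*Proof.* Let $S_0\subset S$ have exactly $N$ points. Given $S_{i-1}$, enclose it in a cube of side $\operatorname{diam}S_{i-1}$ and cut this cube into $\lceil2\Lambda\rceil^d$ equal subcubes. Let $S_i$ be the part of $S_{i-1}$ in a subcube containing the most points.

Then $S_m$ has at least two points. The diameters $D_i=\operatorname{diam}S_i$ satisfy $0<D_i\le D_{i-1}/(2\Lambda)$ for $1\le i\le m$. Choose $p_0\in S_m$. For $1\le i\le m$, choose $p_i\in S_i$ with $|p_i-p_0|\ge D_i/2$. Then $|p_1-p_0|\le D_1\le1/\Lambda$, and for $1\le i<m$,
$$|p_{i+1}-p_0|\le D_{i+1}\le\frac{D_i}{2\Lambda}\le\frac{|p_i-p_0|}\Lambda.\qquad∎$$

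**Proof of Theorem 2.** We may assume $\varepsilon<1$. Put $L=K^2$ and take $n,\Lambda$ from Proposition 6. Take $N$ from Lemma 7 with $m=2n$. We obtain $p_0,\dots,p_{2n}\in A$ and $p'_0,\dots,p'_{2n}\in B$ such that the two lists
$$r_i=|p_i-p_0|,\qquad r'_i=|p'_i-p'_0|\qquad(1\le i\le2n)$$
are $\Lambda$-lacunary.

The statement is symmetric in $A$ and $B$, so we may assume $r_n\ge r'_n$. Put $a_i=r_i/K$ and $b_j=r'_{n+j}/K$ for $1\le i,j\le n$. Since $r'_{n+1}\le r_n/\Lambda$, the list $a_1,\dots,a_n,b_1,\dots,b_n$ is $\Lambda$-lacunary. Let $G$ be the set given by Proposition 6.

For $K$-bi-Lipschitz maps $f$ and $g$, put
$$x=f(p_0)+g(p'_0),\qquad\alpha_i=f(p_i)-f(p_0),\qquad\beta_j=g(p'_{n+j})-g(p'_0)$$
for $1\le i,j\le n$, and put $\alpha_0=\beta_0=0$. For $i,j\ge1$, the vector $\alpha_i$ has size $a_i$ and $\beta_j$ has size $b_j$. All the points $x+\alpha_i+\beta_j$ with $0\le i,j\le n$ belong to $f(A)+g(B)$, and one of them lies in $G$. ∎

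**Proof of Theorem 3(a), and hence of Theorem 1.** If $A$ or $B$ is unbounded, then so is $f(A)+g(B)$, and $E=[0,1]^d$ works.

Otherwise, pass to infinite subsets of $A$ and $B$ of diameter at most $1$. For each integer $K\ge1$, Theorem 2 gives an open periodic set $G_K$ with $\mu(G_K)<\varepsilon2^{-K}$ that meets $f(A)+g(B)$ for all $K$-bi-Lipschitz $f,g$. Put
$$E=[0,1]^d\setminus\bigcup_{K\ge1}G_K.\tag{6}$$
This set is compact and has measure greater than $1-\varepsilon$. Any two bi-Lipschitz maps $f,g$ are $K$-bi-Lipschitz for some integer $K$, so $f(A)+g(B)\not\subset E$. ∎

**Proof of Theorem 3(b).** As above, we may assume that $X$ is bounded. If $A+B\subset X$ with $A,B$ nonempty, then $A$ and $B$ have diameter at most $\operatorname{diam}X$. By the pigeonhole principle, $X$ therefore contains sums of two arbitrarily large finite sets of diameter at most $1$.

For each integer $K\ge1$, choose such a sum $A_K+B_K\subset X$ with summands large enough for Theorem 2 with parameters $K$ and $\varepsilon2^{-K}$. Let $G_K$ be the resulting set, and define $E$ by (6). Given $x$ and $T$, the maps $f(a)=x+Ta$ and $g(b)=Tb$ are $K$-bi-Lipschitz for some integer $K$. Then $x+TX$ contains $f(A_K)+g(B_K)$, which meets $G_K$. ∎

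**Proof of Theorem 3(c).** Fix countable bases for the relative topologies of $A$ and $B$, consisting of nonempty sets of diameter at most $1$. These sets are infinite because $A$ and $B$ are perfect.

List all triples consisting of a basic subset of $A$, a basic subset of $B$ and a positive integer as $(A_m,B_m,K_m)_{m\ge1}$, with each triple repeated infinitely often. Apply Theorem 2 to the $m$-th triple to obtain an open periodic set $G_m$ with $\mu(G_m)<2^{-m}$. By the Borel–Cantelli lemma,
$$Y=\bigcap_{k\ge1}\bigcup_{m\ge k}G_m$$
is a null $G_\delta$ set.

Let $f,g$ be bi-Lipschitz. For each $k$, the set
$$O_k=\Big\{(a,b)\in A\times B:\ f(a)+g(b)\in\bigcup_{m\ge k}G_m\Big\}$$
is open in $A\times B$. It meets every product of basic sets, so it is dense. The space $A\times B$ is nonempty and complete, so Baire's theorem gives a point $(a,b)\in\bigcap_kO_k$. Then $f(a)+g(b)\in Y$. ∎

## 5. Sharpness

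**Both summands must be infinite in Theorem 3(a).** Feng, Lai and Xiong [8] proved the following; see also [12, Theorem 2.1]. If $A=\{a_n\}$ decreases strictly to $0$ and $\limsup a_{n+1}/a_n<1$, then every set of positive measure in $\mathbb R$ contains a bi-Lipschitz image of $A$.

Let $A$ be such a sequence, let $B$ be finite, and let $E$ have positive measure. For small $t>0$, the set $\bigcap_{b\in B}(E-tb)$ has positive measure. It therefore contains some $f(A)$, and then $f(A)+tB\subset E$. So two is exactly the number of infinite summands needed to guarantee the bi-Lipschitz conclusion.

**The set $E$ must depend on $A$ and $B$.** Let $E_0\subset\mathbb R$ be compact and of positive measure. Choose distinct $t_1,t_2,\ldots>0$ successively, so small that each set $E_k=E_{k-1}\cap(E_{k-1}-t_k)$ has positive measure. By compactness there is $x\in\bigcap_kE_k$. Then $E_0$ contains $x+\{t_{2k}:k\ge1\}+\{t_{2k-1}:k\ge1\}$. Thus every set of positive measure contains some sum of two infinite sets.

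## References

1. M. Akcoglu, A. Bellow, R. L. Jones, V. Losert, K. Reinhold-Larsson, M. Wierdl, *The strong sweeping out property for lacunary sequences, Riemann sums, convolution powers, and related matters*, Ergodic Theory Dynam. Systems 16 (1996).
2. J. Bourgain, *Construction of sets of positive measure not containing an affine image of a given infinite structure*, Israel J. Math. 60 (1987), 333–344.
3. Z. Buczolich, B. Hanson, B. Maga, G. Vértesy, *Type 1 and 2 sets for series of translates of functions*, arXiv preprint, May 2018.
4. A. Burgin, C. H. Yip, *The Erdős similarity problem for polynomials and analytic maps*, arXiv:2611.19824.
5. S. J. Eigen, *Putting convergent sequences into measurable sets*, Studia Sci. Math. Hungar. 20 (1985), 411–412.
6. P. Erdős, *Problems*, Math. Balkanica 4 (1974), 203–204.
7. K. J. Falconer, *On a problem of Erdős on sequences and measurable sets*, Proc. Amer. Math. Soc. 90 (1984), 77–78.
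8. D.-J. Feng, C.-K. Lai, Y. Xiong, *Erdős similarity problem via bi-Lipschitz embedding*, Int. Math. Res. Not. (2024).
9. A. Iosevich, A. Yavicoli, *The geometric case of the Erdős Similarity Conjecture. A human exposition of the OpenAI proof*, arXiv:2611.02454.
10. K. Jiang, L. Xi, *The Erdős similarity problem for null sequences with adjacent ratios bounded below*, arXiv:2610.11449.
11. Y. Jung, C.-K. Lai, *Topological Erdős similarity conjecture and strong measure zero sets*, arXiv:2410.01275.
12. Y. Jung, C.-K. Lai, Y. Mooroogen, *Fifty years of the Erdős similarity conjecture*, arXiv:2412.11062.
13. M. N. Kolountzakis, *Infinite patterns that can be avoided by measure*, Bull. London Math. Soc. 29 (1997), 415–424.
14. M. N. Kolountzakis, *Sets of full measure avoiding Cantor sets*, arXiv:2209.10823.
15. N. Mora Cuéllar, A. Iosevich, N. Kulkarni, I. Rojas Aravena, A. Yavicoli, *The Erdős similarity conjecture for two-fold sumsets with a geometric summand*, arXiv:2607.03584.
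16. OpenAI, *The dyadic case of the Erdős similarity conjecture* and *The geometric case of the Erdős similarity conjecture*, preprints, 2026, github.com/openai/math.
17. P. Shmerkin, A. Yavicoli, *Full measure universality for Cantor sets*, arXiv:2503.21079.
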